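\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage[margin=2.9cm]{geometry}
\usepackage{hyperref}

\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\N{\mathbb{N}}
\def\Z{\mathbb{Z}}
\def\T{\mathbb{T}}
\def\ZZ{\mathcal{Z}}
\def\RR{\mathcal{R}}
\def\bn{\mathbf{n}}
\def\ctr{\operatorname{ctr}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thm1}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Uniform property $\Gamma$ for crossed products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every free action of a countably infinite amenable group on a compact metrisable space has a crossed product with uniform property $\Gamma$. Minimality, the small boundary property and the uniform Rokhlin property are not required. More generally, the conclusion holds for any action of such a group on a separable unital nuclear $C^*$-algebra with traces, provided that every trace on the crossed product is induced from the coefficient algebra. It follows that the uniform tracial completions of these crossed products are classified by the simplex of invariant traces. The proof uses an exchange of towers resembling the one by which almost finiteness gives $\ZZ$-stability. We route the exchange through generic group elements, which allows us to use castles that overlap.
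\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

A recurring step in the classification of nuclear $C^*$-algebras is to take a statement which holds at each trace separately, by von Neumann algebra theory, and make it hold at all traces at once. The condition which permits this is uniform property $\Gamma$, introduced in \cite{CETWW} and studied in \cite{CETW}. It asks for approximately central projections which divide every trace evenly. In this paper we consider the question of whether the crossed product of a free action of an infinite amenable group always has this property. We show that it does, and that the coefficient algebra need not be commutative.

\begin{thm1}[cf.\ Theorem~\ref{main} and Lemma~\ref{examples}]\label{intro}
Let $G$ be a countably infinite amenable group acting on a separable unital nuclear $C^*$-algebra $A$ which has a tracial state. If every tracial state on $A\rtimes G$ factors through the conditional expectation onto $A$, then $A\rtimes G$ has uniform property $\Gamma$. In particular, this applies to
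\begin{enumerate}[label=(\roman*)]
\item every free, or essentially free, action of $G$ on a compact metrisable space; and
\item every strongly outer action of $G$ on such an algebra $A$.
\end{enumerate}
\end{thm1}

Connes's theorem \cite{Con} implies that all free ergodic probability measure preserving actions of infinite amenable groups give the same von Neumann algebra. Theorem~\ref{intro} supplies a topological counterpart. Combined with the classification in \cite{TC}, it shows that for a free action the uniform tracial completion of $C(X)\rtimes G$ is determined by the simplex of invariant measures (Corollary~\ref{classification}). It does not depend further on the group, the space or the mean dimension.

We first place the result in context. Uniform property $\Gamma$ follows from $\ZZ$-stability, and it was used in \cite{CETWW} to show that simple nuclear $\ZZ$-stable algebras have finite nuclear dimension. For some time it was unclear whether it could hold without $\ZZ$-stability. The survey \cite{STW} records that this was unknown for the crossed product of Giol and Kerr \cite{GK}, which comes from a minimal homeomorphism of positive mean dimension. It is now known that the property is strictly weaker than $\ZZ$-stability \cite{Vac}, and that it can fail for simple nuclear algebras \cite{Toms}. For simple separable unital nuclear stably finite algebras of infinite dimension, it follows from real rank zero of the uniform tracial ultrapower \cite{OA1}.

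For crossed products, regularity has usually been obtained from towers. Kerr \cite{Kerr} proved that a free minimal almost finite action has a $\ZZ$-stable crossed product, building on \cite{CJKMST}. Ito, Whittaker and Zacharias \cite{IWZ} carried the argument over to groupoids in order to classify tiling $C^*$-algebras. The idea common to these papers is to find towers with the same F{\o}lner shape and nearby bases, and to move one onto another level by level. The resulting matrix units almost commute with the group because the shape is F{\o}lner, and with the functions because the bases are close. In order to add up the contributions of different towers, one asks for the towers to be disjoint and to fill most of the space for every invariant measure simultaneously.

This requirement limits the earlier results, which we now describe. Kerr and Szab\'o \cite[Theorem~9.4]{KS} proved uniform property $\Gamma$ for free actions with the small boundary property. Their projections come from $C(X)$, and by \cite{KLTV} such projections exist only when the small boundary property holds. The closest result to ours is due to Vaccaro \cite{Vac}. He obtained uniform property $\Gamma$ for free minimal actions of abelian groups, and more generally of FC groups, in any mean dimension. His argument passes through stable rank one and Niu's uniform Rokhlin property \cite{Niu}. It is not known whether all free minimal actions of amenable groups have the uniform Rokhlin property (see \cite{Vac,GL}). Without minimality it can fail even for $\Z$, since it implies the marker property \cite{Nar}, which some free $\Z$-actions lack \cite{Shi}. Thus Theorem~\ref{intro}(i) includes actions for which the usual castles do not exist. For noncommutative coefficients, the equivariant $\ZZ$-stability theorem of \cite{OA2} gives uniform property $\Gamma$ when $A$ is simple, stably finite and already $\ZZ$-stable. Theorem~\ref{intro}(ii) makes no such assumption, and $A$ itself need not have uniform property $\Gamma$.

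Our construction resembles the level by level exchange of \cite{CJKMST,Kerr,IWZ} but does not require disjointness. We use finitely many castles, each adapted to one trace, with no control over how they meet. In each castle the map between the bases is spread over a large set of group elements in general position. The exchanges belonging to different castles are then orthogonal with respect to every trace, because their Fourier supports are disjoint. This turns out to be an adequate substitute for disjointness in the space.

Several of the ingredients have precedents. Passing from single traces to all traces by a convex combination is in the spirit of \cite{HKW,BCW,CETWW}. The fourth moment estimate is the classical one for lacunary series, and the last step follows Lindeberg's proof of the central limit theorem. The main new point is Lemma~\ref{exchange}, which gives an exchange whose estimates do not depend on the group elements used to build it. This is what allows us to choose the castles and their weights first, and to put them in general position afterwards.

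The paper is arranged as follows. Section~\ref{sec:traces} fixes notation and describes the tracial von Neumann algebras of the crossed product. In Section~\ref{sec:castles} we introduce an algebraic form of castles and construct the exchange. Section~\ref{sec:generic} produces group elements in general position. We prove the main theorem in Section~\ref{sec:gamma}, and apply it to tracial completions in Section~\ref{sec:completions}.

\section{Traces on crossed products}\label{sec:traces}

Throughout, $G$ is a countably infinite amenable group with identity $e$, and $\alpha$ is an action of $G$ on a separable unital nuclear $C^*$-algebra $A$ which has a tracial state. We write
\[
B=A\rtimes_\alpha G\quad\text{and}\quad B_0=\operatorname{span}\{au_g\mid a\in A,\ g\in G\},
\]
where the $u_g$ are the canonical unitaries. Since $G$ is amenable, the full and reduced crossed products agree, $B$ is nuclear, and the compact convex set $T(B)$ of tracial states is nonempty. An element of $B_0$ is \emph{supported in} $\Sigma\subset G$ if it lies in the span of the sets $Au_g$ with $g\in\Sigma$.

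For $b\in B$ and $\tau\in T(B)$, put $\|b\|_{2,\tau}=\tau(b^*b)^{1/2}$ and $\|b\|_{2,u}=\sup_{\tau\in T(B)}\|b\|_{2,\tau}$. Fix a free ultrafilter $\omega$ on $\N$. The uniform tracial ultrapower $B^\omega$ is the quotient of $\ell^\infty(\N,B)$ by the ideal of sequences with $\lim_{j\to\omega}\|b_j\|_{2,u}=0$. A \emph{limit trace} on $B^\omega$ is a trace of the form $(b_j)\mapsto\lim_{j\to\omega}\tau_j(b_j)$, where $\tau_j\in T(B)$.

\begin{definition}[{\cite[Definition~2.1]{CETWW}}]\label{defgamma}
The algebra $B$ has \emph{uniform property $\Gamma$} if, for every $d\in\N$, there are projections $q_1,\dots,q_d\in B^\omega$ which sum to $1$, commute with the image of $B$, and satisfy $\tau(q_ib)=\tau(b)/d$ for all $i$, all $b\in B$ and all limit traces $\tau$.
\end{definition}

\begin{definition}
We call $\alpha$ \emph{tracially free} if $\tau(au_g)=0$ for all $\tau\in T(B)$, $a\in A$ and $g\neq e$.
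\end{definition}

This is the hypothesis of Theorem~\ref{intro}. When it holds, restriction identifies $T(B)$ with the simplex of $G$-invariant tracial states on $A$.

Given $\tau\in T(B)$ with GNS representation $\pi_\tau$, we write
\[
M_\tau=\pi_\tau(B)''\quad\text{and}\quad N_\tau=\pi_\tau(A)''.
\]
We suppress $\pi_\tau$ from the notation, and also write $\tau$ for the faithful normal trace on $M_\tau$.

An action on a compact metrisable space $X$ is \emph{essentially free} if the fixed point set of each $g\ne e$ is null for every invariant Borel probability measure. The action $\alpha$ is \emph{strongly outer} if, for each $g\neq e$ and each $\alpha_g$-invariant tracial state $\rho$ on $A$, the extension of $\alpha_g$ to $\pi_\rho(A)''$ is not inner. The following fact is well known; see \cite{KTT} for the commutative case.

\begin{lemma}\label{examples}
Essentially free actions on compact metrisable spaces are tracially free, and so are strongly outer actions.
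\end{lemma}

\begin{proof}
Fix $\tau\in T(B)$ and $g\neq e$. Let $c$ be the image of $u_g$ under the trace preserving conditional expectation $M_\tau\to N_\tau$. Then $\tau(au_g)=\tau(ac)$ and $ca=\alpha_g(a)c$ for all $a\in N_\tau$. We show that $c=0$.

If $A=C(X)$, then $N_\tau=L^\infty(X,\mu)$ for an invariant measure $\mu$. Letting $a$ run through a countable dense subset of $C(X)$ shows that $c$ vanishes almost everywhere off the fixed point set of $g$. This settles the first case.

In the second case, suppose that $c\neq0$. Both $c^*c$ and $cc^*$ are central in $N_\tau$, so the polar part of $c$ is a unitary in $N_\tau z$ for some nonzero central projection $z\in N_\tau$. From $c=cz=\alpha_g(z)c$ we get $z\leq\alpha_g(z)$, and hence $z=\alpha_g(z)$ by comparing traces. The polar part of $c$ implements $\alpha_g$ on $N_\tau z$. Therefore the tracial state $\tau(z\,\cdot)/\tau(z)$ contradicts strong outerness.
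\end{proof}

We will need the bases of our towers to lie in the coefficient algebra. This is provided by the next lemma, whose last step is the usual proof of Maharam's lemma.

\begin{lemma}\label{bases}
Suppose that $\alpha$ is tracially free, and let $\tau\in T(B)$. Then $M_\tau$ is of type $\mathrm{II}_1$, and every projection in $M_\tau$ is Murray--von Neumann equivalent to a projection in $N_\tau$.
\end{lemma}

\begin{proof}
The infinitely many unitaries $u_g$ are orthonormal for every tracial state on $B$. Hence $B$ has no nonzero finite dimensional representation, and the finite von Neumann algebra $M_\tau$ is of type $\mathrm{II}_1$.

Let $Z$ be the centre of $M_\tau$, and let $\ctr\colon M_\tau\to Z$ be the centre-valued trace. If $z\in Z$ is a projection, then $\tau(z\,\cdot)$ is a multiple of a tracial state on $B$, so $z$ is orthogonal in $L^2(M_\tau,\tau)$ to $Au_g$ for every $g\ne e$. This Hilbert space is the orthogonal sum of the closures of the spaces $Au_g$. It follows that $Z\subset N_\tau$.

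We claim that $pN_\tau p\neq Zp$ for every nonzero projection $p\in N_\tau$. Suppose that equality holds, and choose a character $\chi$ of $Z$ with $\chi(\ctr(p))>0$. Then $\rho=\chi\circ\ctr$ restricts to a $G$-invariant tracial state on $N_\tau$. Let $Q$ be the quotient of $N_\tau$ by $\{a\mid\rho(a^*a)=0\}$. The image $\bar p$ of $p$ is nonzero and satisfies $\bar pQ\bar p=\C\bar p$. The ideal $I$ which it generates is therefore an algebra of compact operators, and it is a matrix algebra because it has a faithful bounded trace. The $G$-translates of $I$ are simple unital ideals, so any two are equal or orthogonal. Their units all have the same positive trace, so there are only finitely many of them. Their sum $Q_0$ is a finite dimensional $G$-invariant direct summand of $Q$. We obtain a covariant representation of $(A,G,\alpha)$ on $L^2(Q_0,\rho)$, and hence a finite dimensional representation of $B$. This contradiction proves the claim.

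Given a nonzero projection $p\in N_\tau$, the claim provides a projection $q\in pN_\tau p$ which is not in $Zp$. Let $z\in Z$ be the spectral projection of $\ctr(p)-2\ctr(q)$ for $[0,\infty)$, and put $q'=qz+(p-q)(1-z)$. Then $\ctr(q')\leq\ctr(p)/2$, and $q'\neq0$ since otherwise $q=p(1-z)$. By iterating, we find below $p$ nonzero projections in $N_\tau$ whose centre-valued traces have arbitrarily small norm.

Now let $f\in M_\tau$ be a projection, and choose a maximal projection $p\in N_\tau$ with $\ctr(p)\leq\ctr(f)$. If equality fails, then $\ctr(f)-\ctr(p)\geq\gamma z$ for some $\gamma>0$ and some nonzero projection $z\in Z$. In that case $(1-p)z\neq0$, and we can enlarge $p$ by a nonzero subprojection of $(1-p)z$ in $N_\tau$ with centre-valued trace at most $\gamma z$. Thus $\ctr(p)=\ctr(f)$, and $p$ is equivalent to $f$.
\end{proof}

\section{Castles and the exchange of towers}\label{sec:castles}

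From now on we assume that $\alpha$ is tracially free. By a \emph{shape} we mean a tuple $\bn=(n_1,\dots,n_k)$ of positive integers. We write $|\bn|=\sum_in_i$ and $F_\bn=\bigoplus_iM_{n_i}(\C)$, and denote the matrix entries of $f\in F_\bn$ by $f_{iab}$.

\begin{definition}\label{defcastle}
An \emph{approximate castle} of shape $\bn$ in a unital $C^*$-algebra consists of positive contractions $p_i$ and contractions $x^\kappa_{ia}$, indexed by $1\leq i\leq k$, $1\leq a\leq n_i$ and $\kappa\in\{0,1\}$. It is a \emph{castle} if each $p_i$ is a projection and
\[
(x^\kappa_{ia})^*x^{\kappa'}_{i'a'}=\delta_{\kappa\kappa'}\delta_{ii'}\delta_{aa'}\,p_i
\]
for all values of the indices. The \emph{defect} of an approximate castle at a tracial state $\tau$ is
\[
\Delta(\tau)=\sum_i\|p_i^2-p_i\|_{2,\tau}^2+\sum\big\|(x^\kappa_{ia})^*x^{\kappa'}_{i'a'}-\delta_{\kappa\kappa'}\delta_{ii'}\delta_{aa'}\,p_i\big\|_{2,\tau}^2.
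\]
To an approximate castle we associate the linear map
\[
\pi(f)=\sum_{\kappa,i,a,b}f_{iab}\,x^\kappa_{ia}(x^\kappa_{ib})^*\qquad(f\in F_\bn).
\]
An approximate castle in $B$ is \emph{algebraic} if every $p_i$ lies in $A$ and every $x^\kappa_{ia}$ lies in $B_0$.
\end{definition}

The defect is a continuous affine function of $\tau$. For a castle, $\pi$ is a $*$-homomorphism. One should think of a castle as having, for each $i$, a pair of towers of height $n_i$ labelled by $\kappa$. The \emph{levels} $x^\kappa_{ia}(x^\kappa_{ia})^*$ are pairwise orthogonal projections, and each is equivalent to the \emph{base} $p_i$.

\begin{remark}
Let $G$ act freely on $X$, and let $\tau$ come from an invariant measure. The Ornstein--Weiss theorem \cite{OW} gives disjoint measurable towers with F{\o}lner shapes $S_i$ which cover most of the space. Cut the bases into small pieces, and split each into two equivalent halves $W_i^0$ and $W_i^1$, with a partial isometry $y_i\in M_\tau$ from the first to the second. Then $p_i=1_{W_i^0}$, $x^0_{ig}=u_gp_i$ and $x^1_{ig}=u_gy_i$, for $g\in S_i$, form a castle in $M_\tau$. The element $\sum x^1_{ig}(x^0_{ig})^*$ is a level by level exchange of the kind used in \cite{CJKMST,Kerr,IWZ}.
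\end{remark}

For general $A$, Connes's theorem takes the place of the Ornstein--Weiss theorem.

\begin{lemma}\label{onetrace}
Let $\sigma\in T(B)$, let $S\subset B$ be a finite set of contractions, and let $\beta>0$. There are a shape $\bn$ and contractions $f_s\in F_\bn$, for $s\in S$, with the following property. For every $\eta>0$ there is an algebraic approximate castle of shape $\bn$ such that
\[
\Delta(\sigma)<\eta\quad\text{and}\quad\sum_{s\in S}\|s-\pi(f_s)\|_{2,\sigma}^2<\beta.
\]
\end{lemma}

\begin{proof}
Since $B$ is separable and nuclear, $M_\sigma$ is injective with separable predual, and is therefore hyperfinite (see \cite{Con}, and \cite[Chapter~XVI]{Tak} for algebras with centre). Choose a finite dimensional unital subalgebra $F\subset M_\sigma$ such that $\sum_s\|s-f_s\|_{2,\sigma}^2<\beta$, where $f_s$ is the conditional expectation of $s$ onto $F$. Identify $F$ with some $F_\bn$, with matrix units $e_{iab}$.

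By Lemma~\ref{bases}, each $e_{i11}$ is the sum of two equivalent projections, and these are equivalent to a projection $p_i\in N_\sigma$. Let $y_i^0$ and $y_i^1$ be partial isometries from $p_i$ onto the two summands. The elements $p_i$ and $x^\kappa_{ia}=e_{ia1}y_i^\kappa$ form a castle in $M_\sigma$ whose associated map is the inclusion of $F$. By Kaplansky's density theorem, we can approximate the $p_i$ in $\|\cdot\|_{2,\sigma}$ by positive contractions in $A$, and the $x^\kappa_{ia}$ by contractions in $B_0$. Sufficiently good approximations have both of the required properties.
\end{proof}

We now define the exchange. Consider an approximate castle of shape $\bn$, an integer $m\geq2$, and any unitaries $v_1,\dots,v_m$ in the ambient algebra. Put
\[
D_i=\frac1m\sum_{r=1}^mv_r^*p_iv_r\quad\text{and}\quad C_i=(D_i+m^{-1/2})^{-1/2}.
\]
For $1\leq r<t\leq m$, let
\begin{equation}\label{wrt}
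w_{rt}=\frac1m\sum_{i,a}x^1_{ia}\,v_r\,C_i\,v_t^*\,(x^0_{ia})^*.
\end{equation}
The \emph{exchange} $w$ and its \emph{variance} $V$ are given by
\begin{equation}\label{wV}
w=\sum_{r<t}w_{rt}\quad\text{and}\quad V=\sum_{r<t}(w_{rt}w_{rt}^*+w_{rt}^*w_{rt}).
\end{equation}
The reason for this formula is Poincar\'e recurrence. A single unitary may move a base entirely off itself, but some of the products $v_rv_t^*$ must bring part of it back when $m$ is large. The factor $C_i$ compensates for the frequency of these returns.

\begin{lemma}\label{exchange}
Consider a castle in a unital $C^*$-algebra with a tracial state $\tau$. For any unitaries $v_1,\dots,v_m$ and any contraction $f\in F_\bn$, we have
\begin{enumerate}[label=(\roman*)]
\item $w^2=0$;
\item $[w+w^*,\pi(f)]=0$;
\item $0\leq V\leq1$; and
\item $|\tau((V-\tfrac12)\pi(f))|\leq2|\bn|m^{-1/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
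For all $r,t\in\{1,\dots,m\}$, put $c_{irt}=m^{-1}p_iv_rC_iv_t^*p_i$. Since $x^\kappa_{ia}=x^\kappa_{ia}p_i$, we have $w_{rt}=\sum_{i,a}x^1_{ia}c_{irt}(x^0_{ia})^*$. Statement (i) holds because $(x^0_{ia})^*x^1_{i'a'}=0$. The castle relations also give
\[
\pi(f)w_{rt}=\sum_{i,a,b}f_{iab}\,x^1_{ia}c_{irt}(x^0_{ib})^*=w_{rt}\pi(f).
\]
Applying this to $f$ and $f^*$ proves (ii).

For (iii), we compute
\begin{equation}\label{Vformula}
V=\sum_{i,a}x^1_{ia}\Big(\sum_{r<t}c_{irt}c_{irt}^*\Big)(x^1_{ia})^*+\sum_{i,a}x^0_{ia}\Big(\sum_{r<t}c_{irt}^*c_{irt}\Big)(x^0_{ia})^*.
\end{equation}
As $c_{irt}^*=c_{itr}$, each of the inner sums is dominated by
\[
\sum_{r,t=1}^mc_{irt}c_{irt}^*=\frac1m\sum_{r=1}^mp_iv_r\,C_iD_iC_i\,v_r^*p_i\leq p_i.
\]
Hence $V$ is dominated by the sum of the levels, which is a projection.

For (iv), write $\delta=m^{-1/2}$ and $\theta_i=\sum_{r<t}\|c_{irt}\|_{2,\tau}^2$. Taking the trace of the last display gives
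\[
2\theta_i+\sum_{r=1}^m\|c_{irr}\|_{2,\tau}^2=\tau\big(D_i^2(D_i+\delta)^{-1}\big).
\]
We have $D_i-\delta\leq D_i^2(D_i+\delta)^{-1}\leq D_i$ and $\tau(D_i)=\tau(p_i)$. Also $\|c_{irr}\|^2\leq m^{-2}\delta^{-1}$, so the diagonal terms contribute at most $m^{-1}\delta^{-1}=\delta$. Therefore $|2\theta_i-\tau(p_i)|\leq2\delta$. Finally, \eqref{Vformula} and the castle relations show that
\[
\tau(V\pi(f))=\sum_{i,a}2\theta_if_{iaa}\quad\text{and}\quad\tfrac12\tau(\pi(f))=\sum_{i,a}\tau(p_i)f_{iaa},
\]
from which (iv) follows.
\end{proof}

For approximate castles, the same statements hold up to an error which is controlled by the defect. It is important that the constant below depends neither on the trace nor on the unitaries.

\begin{lemma}\label{approxexchange}
Fix a shape $\bn$, an integer $m\geq2$, finitely many contractions $f_s\in F_\bn$, and $\eta>0$. There is $K>0$ such that, for every approximate castle of shape $\bn$ in $B$, all unitaries $v_1,\dots,v_m\in B$, every $\tau\in T(B)$ and every $s$, each of the four numbers
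\begin{equation}\label{errors}
\begin{gathered}
\|w^2\|_{2,\tau},\qquad\|[w+w^*,\pi(f_s)]\|_{2,\tau},\qquad\|(V-1)_+\|_{2,\tau},\\
|\tau((V-\tfrac12)\pi(f_s))|-2|\bn|m^{-1/2}
\end{gathered}
\end{equation}
is at most $\eta+K\Delta(\tau)$.
\end{lemma}

\begin{proof}
The numbers in \eqref{errors} are bounded in terms of $\bn$ and $m$ alone. If no $K$ works, there is therefore a sequence of approximate castles, tuples of unitaries and traces $\tau_j$ for which the defects tend to zero while a fixed one of these numbers exceeds $\eta$. Consider the quotient of $\ell^\infty(\N,B)$ by the ideal of sequences with $\lim_{j\to\omega}\|b_j\|_{2,\tau_j}=0$, equipped with the trace $\lim_{j\to\omega}\tau_j$. The sequence of approximate castles defines a castle in this quotient. The quotient map respects continuous functional calculus, so the exchange and variance of this castle are represented by the sequences of exchanges and variances. This contradicts Lemma~\ref{exchange}.
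\end{proof}

\section{Group elements in general position}\label{sec:generic}

We will take the unitaries $v_r$ to be canonical unitaries. For an algebraic approximate castle, the elements $C_i$ then lie in $A$. Hence they have no effect on the support of $w_{rt}$, even though they depend on all of the $v_r$. The following lemma is designed to exploit this.

\begin{lemma}\label{generic}
Let $\Lambda$ be a finite set, let $\Sigma\subset G$ be finite, and let $L\in\N$. There are elements $g_\lambda\in G$, for $\lambda\in\Lambda$, with the following property. Consider any product of at most $L$ factors, each of which is either an element of $B_0$ supported in $\Sigma$, or one of $u_{g_\lambda}$ and $u_{g_\lambda}^*$ for an index $\lambda$. If some index is used in exactly one factor, then every $\tau\in T(B)$ vanishes on the product.
\end{lemma}

\begin{proof}
Let $W$ be the finite set of formal words of length at most $L$, in the elements of $\Sigma$ and symbols $g_\lambda^{\pm1}$, in which some index occurs exactly once. Choose the $g_\lambda$ independently and uniformly from a finite subset of $G$ of cardinality $N>|W|$. Given a word in $W$, fix all variables other than one which occurs exactly once. At most one value of the remaining variable makes the word equal to $e$. So each word equals $e$ with probability at most $1/N$, and there is a choice for which none does. For this choice, each product in the statement is supported in $G\setminus\{e\}$. The conclusion follows because $\alpha$ is tracially free.
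\end{proof}

\section{Uniform property $\Gamma$ of crossed products}\label{sec:gamma}

In this section we prove the main result (Theorem~\ref{main}). Since the order in which the choices are made is essential, we begin with an outline.

For each trace $\sigma$, Lemma~\ref{onetrace} provides an approximate castle whose exchange is almost central in $\|\cdot\|_{2,\sigma}$. At other traces it may be far from central. By Lemma~\ref{approxexchange}, all of the errors are bounded in terms of one continuous affine function $h$ on $T(B)$. This function is small at $\sigma$ and does not depend on the unitaries $v_r$. A separation argument then gives finitely many castles, and weights $\lambda_j$, such that $\sum_j\lambda_jh_j$ is small at every trace.

Only at this point do we choose the unitaries, using Lemma~\ref{generic}. Let $z_j$ be the sum of the $j$-th exchange and its adjoint. The average $\sum_j\lambda_jz_j$ is almost central, but it could be close to zero. We use $\sum_j\lambda_j^{1/2}z_j$ instead. By orthogonality, the squared norms of its commutators and its variance are the $\lambda$-averages of those of the $z_j$. Thus the former are small and the latter is close to $1/2$. We lose control of the operator norm, but retain a bound on the fourth moment. This is enough to convert these elements into approximately central Haar unitaries, and functional calculus then gives the projections.

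\begin{prop}\label{gaussian}
For every finite set $S\subset B$ and every $\epsilon>0$, there is a self-adjoint $z\in B$ such that, for all $s\in S$ and $\tau\in T(B)$,
\begin{enumerate}[label=(\roman*)]
\item $\|[z,s]\|_{2,\tau}\leq\epsilon$;
\item $|\tau(zs)|\leq\epsilon$;
\item $|\tau(z^2s)-\tfrac12\tau(s)|\leq\epsilon$; and
\item $\tau(z^4)\leq49$.
\end{enumerate}
\end{prop}

\begin{proof}
Condition (iv) gives $\tau(z^2)\leq7$, so (i)--(iii) are stable under small norm perturbations of $S$. We may therefore assume that $S$ consists of contractions in $B_0$. Choose $0<\beta<1/3$ such that
\[
147\beta\leq\epsilon^2\quad\text{and}\quad15\beta+(3\beta)^{1/2}\leq\epsilon.
\]

We first work at a single trace $\sigma\in T(B)$. Let $\bn$ and $f_s$ be given by Lemma~\ref{onetrace}, and choose $m\geq2$ with $2|\bn|m^{-1/2}\leq\beta$. For an approximate castle of shape $\bn$, write $d_s=s-\pi(f_s)$. There is $R\geq1$, depending only on $\bn$ and $m$, which bounds the norms of $w$, $\pi(f_s)$ and $d_s$ for all such approximate castles and all choices of unitaries. Let $K$ be given by Lemma~\ref{approxexchange} for $\eta=\beta/R^2$. Use Lemma~\ref{onetrace} to choose an algebraic approximate castle with $R^2K\Delta(\sigma)<\beta$ and $\sum_s\|d_s\|_{2,\sigma}^2<\beta$. Then
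\[
h(\tau)=\beta+R^2K\Delta(\tau)+\sum_{s\in S}\|d_s\|_{2,\tau}^2
\]
is a continuous affine function on $T(B)$, and $h(\sigma)<3\beta$. For every $\tau\in T(B)$ and every choice of unitaries,
\begin{equation}\label{hbound}
\text{each of the numbers in \eqref{errors} is at most }h(\tau)/R^2.
\end{equation}

By compactness, there are finitely many approximate castles obtained in this way, indexed by $j\in\{1,\dots,J\}$, such that $\min_jh_j(\tau)<3\beta$ for every $\tau$. We attach the index $j$ to all of the data belonging to the $j$-th one. The compact convex set $\{(h_j(\tau))_j\mid\tau\in T(B)\}\subset\R^J$ is disjoint from $[3\beta,\infty)^J$. A linear functional which separates them strictly, and is larger on the second set, has nonnegative coefficients. After normalising it, we obtain $\lambda_j\geq0$ with $\sum_j\lambda_j=1$ and
\begin{equation}\label{minimax}
\sum_j\lambda_jh_j(\tau)<3\beta\quad\text{for every }\tau\in T(B).
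\end{equation}
Listing every approximate castle $N$ times, and dividing the weights by $N$, preserves \eqref{minimax}. By taking $N$ large we may therefore also assume that
\begin{equation}\label{smallweights}
\sum_j\lambda_j^2(2R_j)^4\leq1.
\end{equation}

We now choose the unitaries. Let $P\subset B_0$ be the finite set consisting of $1$, the elements of $S$, and all of the elements $d_{j,s}d_{j,s}^*$ and $d_{j,s}^*d_{j,s}$. Let $\Sigma\subset G$ be a finite symmetric set which contains $e$ and supports the elements of $P$, as well as the elements $x^\kappa_{ia}$ of all of our approximate castles. Apply Lemma~\ref{generic} with $\Lambda=\{(j,r)\mid1\leq r\leq m_j\}$ and $L=20$. For the $j$-th approximate castle take $v_r=u_{g_{(j,r)}}$, and form $w_{j,rt}$, $w_j$ and $V_j$ as in \eqref{wrt} and \eqref{wV}. Set
\[
z_j=w_j+w_j^*,\qquad Y_j=w_jw_j^*+w_j^*w_j,\qquad z=\sum_j\lambda_j^{1/2}z_j.
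\]
Note that $z_j^2\leq2Y_j$, the difference being $(w_j-w_j^*)(w_j-w_j^*)^*$.

Each summand in \eqref{wrt} is a product of five factors of the kind allowed in Lemma~\ref{generic}, and uses each of the two indices $(j,r)$ and $(j,t)$ once. If $r<t$, $r'<t'$ and $(r,t)\neq(r',t')$, then one of these four numbers differs from the other three. Expanding products and applying Lemma~\ref{generic}, we obtain the following for every $\tau\in T(B)$.
\begin{enumerate}[label=(\alph*)]
\item $\tau(z_js)=0$ for $s\in S$.
\item $\tau(z_jz_ls)=0$ and $\tau([z_j,s]^*[z_l,s])=0$ for $s\in S$ and $j\neq l$.
\item $\tau(Y_jc)=\tau(V_jc)$ for $c\in P$.
\item $\tau(Y_jY_l)=\tau(V_jV_l)$ for $j\neq l$.
\item $\tau(z_{j_1}z_{j_2}z_{j_3}z_{j_4})=0$ if one of $j_1,\dots,j_4$ differs from the other three.
\end{enumerate}
Condition (ii) follows at once from (a). For the remaining conditions we fix $\tau\in T(B)$ and $s\in S$, and write $\|\cdot\|_2$ for $\|\cdot\|_{2,\tau}$ and $h_j$ for $h_j(\tau)$.

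We verify (i). Fix $j$, and write $d=d_{j,s}$. Using (c), the inequality $V_j\leq1+(V_j-1)_+$ and \eqref{hbound}, we have
\[
\|z_jd\|_2^2\leq2\tau(Y_jdd^*)=2\tau(V_jdd^*)\leq2\|d\|_2^2+2R_j^2\|(V_j-1)_+\|_2\leq4h_j.
\]
In the same way $\|dz_j\|_2^2\leq4h_j$. The number $\|[z_j,\pi_j(f_{j,s})]\|_2$ is at most $h_j/R_j^2$ by \eqref{hbound}, and is also at most $4R_j^2$. So its square is at most $4h_j$. Since $s=\pi_j(f_{j,s})+d$, it follows that $\|[z_j,s]\|_2\leq6h_j^{1/2}$. By (b) and \eqref{minimax},
\[
\|[z,s]\|_2^2=\sum_j\lambda_j\|[z_j,s]\|_2^2\leq108\beta\leq\epsilon^2.
\]

Next, we verify (iii). We have $z_j^2=Y_j+w_j^2+(w_j^*)^2$, so (c) gives
\[
|\tau(z_j^2s)-\tfrac12\tau(s)|\leq2\|w_j^2\|_2+|\tau((V_j-\tfrac12)\pi_j(f_{j,s}))|+|\tau((V_j-\tfrac12)d)|.
\]
By \eqref{hbound}, the first term is at most $2h_j$, and the second is at most $\beta+h_j\leq2h_j$. The element $V_j-\frac12$ is the sum of a contraction and $(V_j-1)_+$. Hence the third term is at most $\|d\|_2+R_j\|(V_j-1)_+\|_2\leq h_j^{1/2}+h_j$. By (b), \eqref{minimax} and concavity of the square root,
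\[
|\tau(z^2s)-\tfrac12\tau(s)|\leq\sum_j\lambda_j(5h_j+h_j^{1/2})\leq15\beta+(3\beta)^{1/2}\leq\epsilon.
\]

It remains to verify (iv). By (e), the only terms which contribute to $\tau(z^4)$ are those with four equal indices and those with two pairs of equal indices. For $j\neq l$, the Cauchy--Schwarz inequality and (d) give
\[
|\tau(z_jz_lz_jz_l)|\leq\tau(z_j^2z_l^2)\leq4\tau(Y_jY_l)=4\tau(V_jV_l).
\]
There are three ways to pair four positions, and so
\[
\tau(z^4)\leq\sum_j\lambda_j^2\|z_j\|^4+12\sum_{j\neq l}\lambda_j\lambda_l\,\tau(V_jV_l)\leq1+12\Big\|\sum_j\lambda_jV_j\Big\|_2^2,
\]
where we used \eqref{smallweights}. By \eqref{hbound} we have $\|V_j\|_2\leq1+h_j$. Hence the last norm is at most $1+3\beta\leq2$, which gives $\tau(z^4)\leq49$.
\end{proof}

We now pass from these self-adjoint elements to unitaries.

\begin{lemma}\label{haar}
For every finite set $S\subset B$, every $N\in\N$ and every $\epsilon>0$, there is a unitary $U\in B$ such that
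\[
\|[U,s]\|_{2,u}<\epsilon\quad\text{and}\quad|\tau(U^ks)|<\epsilon
\]
for all $s\in S$, $\tau\in T(B)$ and $1\leq|k|\leq N$.
\end{lemma}

\begin{proof}
We may assume that $S$ is a self-adjoint set of contractions, and then it suffices to treat $k>0$. Choose $0<t\leq1/N$ with $16N^3t<\epsilon/3$. Then choose $n\in\N$ with $(1-t^2/4)^n<\epsilon/3$, and finally $\eta>0$ with
\[
n\eta<\epsilon\quad\text{and}\quad4(N^2+2)\eta/t^2<\epsilon/3.
\]
Put $U_0=1$. Given $U_{j-1}$, let $z_j$ be provided by Proposition~\ref{gaussian} for the tolerance $\eta$ and the finite set
\[
S_j=\{U_{j-1}\}\cup\{U_{j-1}^ks\mid s\in S,\ 0\leq k\leq N\},
\]
and put $U_j=e^{itz_j}U_{j-1}$. We show that $U=U_n$ has the required properties.

Differentiating $\theta\mapsto e^{i\theta z_j}ce^{-i\theta z_j}$ shows that $\|[e^{itz_j},c]\|_{2,u}\leq t\|[z_j,c]\|_{2,u}\leq\eta$ for $c\in S_j$. It follows that $\|[U_n,s]\|_{2,u}\leq n\eta<\epsilon$ for $s\in S$, and that
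\begin{equation}\label{powers}
\|U_j^k-e^{iktz_j}U_{j-1}^k\|_{2,u}\leq N^2\eta\qquad(1\leq k\leq N).
\end{equation}
For every $\tau\in T(B)$ we have $\tau(|z_j|^3)\leq49^{3/4}<24$. Hence, for $0\leq\theta\leq1$ and $c\in S_j$, Taylor's theorem and Proposition~\ref{gaussian} give
\begin{equation}\label{taylor}
\big|\tau(e^{i\theta z_j}c)-(1-\theta^2/4)\tau(c)\big|\leq2\eta+4\theta^3.
\end{equation}
We apply \eqref{taylor} with $\theta=kt$ and $c=U_{j-1}^ks$, and combine it with \eqref{powers}, to obtain
\[
|\tau(U_j^ks)|\leq(1-t^2/4)\,|\tau(U_{j-1}^ks)|+(N^2+2)\eta+4N^3t^3.
\]
Iterating this inequality and summing the geometric series yields
\[
|\tau(U_n^ks)|\leq(1-t^2/4)^n+4(N^2+2)\eta/t^2+16N^3t<\epsilon.\qedhere
\]
\end{proof}

\begin{thm}\label{main}
The crossed product of a tracially free action of a countably infinite amenable group on a separable unital nuclear $C^*$-algebra with a tracial state has uniform property $\Gamma$.
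\end{thm}

\begin{proof}
Fix $d\in\N$, and let $1\in S_1\subset S_2\subset\cdots$ be finite subsets of $B$ with dense union. Divide the circle $\T$ into $d$ arcs of equal length. For each $j\in\N$, choose pairwise orthogonal positive contractions $\varphi_{1,j},\dots,\varphi_{d,j}\in C(\T)$, supported in these arcs, such that $\int\varphi_{i,j}\to1/d$ as $j\to\infty$. Here we integrate against normalised Haar measure.

By approximating these functions uniformly by trigonometric polynomials and applying Lemma~\ref{haar}, we find unitaries $U_j\in B$ such that
\[
\|[\varphi_{i,j}(U_j),s]\|_{2,u}<\frac1j\quad\text{and}\quad\Big|\tau(\varphi_{i,j}(U_j)s)-\tau(s)\int\varphi_{i,j}\Big|<\frac1j
\]
for all $i$, all $s\in S_j$ and all $\tau\in T(B)$. Let $q_i\in B^\omega$ be represented by $(\varphi_{i,j}(U_j))_j$. The $q_i$ are pairwise orthogonal positive contractions which commute with $B$, and $\tau(q_ib)=\tau(b)/d$ for every $b\in B$ and every limit trace $\tau$.

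The positive contractions $1-\sum_i\varphi_{i,j}(U_j)$ have traces tending to zero uniformly on $T(B)$, so $\sum_iq_i=1$. Multiplying this equation by $q_i$ shows that $q_i$ is a projection.
\end{proof}

Theorem~\ref{intro} follows from Theorem~\ref{main} and Lemma~\ref{examples}.

\section{Tracial completions of crossed products}\label{sec:completions}

The \emph{uniform tracial completion} $\overline{B}^{T(B)}$, introduced by Ozawa \cite{Oz}, is the $C^*$-algebra of norm bounded $\|\cdot\|_{2,u}$-Cauchy sequences in $B$, modulo the $\|\cdot\|_{2,u}$-null sequences. When $B$ has a unique trace $\tau$, it is the von Neumann algebra $M_\tau$. We use the following classification theorem.

\begin{thm}[{\cite{TC}}]\label{TCthm}
Let $B_1$ and $B_2$ be separable unital nuclear $C^*$-algebras which have tracial states and uniform property $\Gamma$. If $T(B_1)$ and $T(B_2)$ are affinely homeomorphic, then the uniform tracial completions of $B_1$ and $B_2$ are isomorphic.
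\end{thm}

Let $\RR$ be the hyperfinite $\mathrm{II}_1$ factor. For a compact space $K$, the \emph{trivial $W^*$-bundle} $C_\sigma(K,\RR)$ is the algebra of norm bounded, $\|\cdot\|_2$-continuous functions from $K$ to $\RR$.

\begin{cor}\label{classification}
For actions as in Theorem~\ref{intro}, the uniform tracial completion of $A\rtimes G$ depends, up to isomorphism, only on the simplex of $G$-invariant tracial states on $A$. If the set $K$ of extreme points of this simplex is compact, then the completion is isomorphic to $C_\sigma(K,\RR)$.
\end{cor}

\begin{proof}
The simplex in question is affinely homeomorphic to $T(A\rtimes G)$, so the first statement follows from Theorems~\ref{main} and \ref{TCthm}. If $K$ is compact, then this simplex consists of the probability measures on $K$. It is therefore also the trace simplex of $C(K)\otimes M_{2^\infty}$. The latter algebra has uniform property $\Gamma$, and its uniform tracial completion is $C_\sigma(K,\RR)$.
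\end{proof}

In particular, consider two free actions of countably infinite amenable groups on compact metrisable spaces. If their simplices of invariant measures are affinely homeomorphic, then their crossed products have isomorphic uniform tracial completions. This holds even when one is a Cantor system and the other has infinite mean dimension.

\begin{remark}
There are two natural ways in which one might try to strengthen Theorem~\ref{intro}(i), and both fail. The crossed product need not be $\ZZ$-stable, even for a minimal homeomorphism \cite{GK}. Nor can the projections in Definition~\ref{defgamma} be represented by sequences in $C(X)$ in general, since for free actions this is equivalent to the small boundary property \cite{KS,KLTV}. Our proof does not produce disjoint towers, and it leaves open the question of whether every free minimal action of an amenable group has the uniform Rokhlin property.
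\end{remark}

\end{document}
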